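# Stable Solutions of the Allen–Cahn Equation with Caffarelli–Córdoba Potentials in 3D are One-Dimensional

Claude

*Autonomous unpublished manuscript*

**Abstract.** The potentials $(1-u^2)^\alpha$, $0\le\alpha\le2$, connect the free boundary Allen–Cahn problem ($\alpha=0$) to the classical Allen–Cahn equation ($\alpha=2$). The stable De Giorgi conjecture in $\mathbb R^3$ has recently been proved at these two endpoints. For intermediate exponents the transition layers interact, and their free boundaries can be singular.

We prove the conjecture in $\mathbb R^3$ for every $\alpha\in(0,2)$, with no assumption on the growth of the energy. For $\alpha\ge2/3$, a range that includes the double obstacle potential, we assume no regularity of the free boundary, and we also prove De Giorgi's conjecture for monotone solutions in $\mathbb R^4$. The proof follows the Gauss–Bonnet strategy of Chan, Fernández-Real, Figalli and Serra. The main new ingredient is a way to separate interacting layers in the stability inequality by means of a convex function of the gradient.

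## 1. Introduction

### 1.1. The Caffarelli–Córdoba family

Caffarelli and Córdoba [CC] studied the phase transition energies
$$
J(u;B)=\int_B\big\{|\nabla u|^2+(1-u^2)^\alpha\big\}\,dx,\qquad |u|\le1,\qquad \alpha\in[0,2],
$$
where the potential is read as $\mathbf 1_{(-1,1)}(u)$ if $\alpha=0$. The case $\alpha=2$ is the Allen–Cahn energy. The case $\alpha=1$ is the double obstacle model of deep quench phase separation [BE].

Throughout the paper $\alpha\in(0,2)$ and $g(t):=(1-t^2)^{\alpha/2}$. Critical points solve
$$
\Delta u=g(u)g'(u)\quad\text{in }\Omega:=\{|u|<1\},\qquad \nabla u=0\quad\text{on }\partial\Omega. \tag{1.1}
$$
The one-dimensional transition $U$, defined by $U'=g(U)$ and $U(0)=0$, reaches $\pm1$ at the finite points $\pm a$. We extend it by $\pm1$ outside $[-a,a]$. Near each well, (1.1) is a perturbation of the Alt–Phillips free boundary problem [AP].

### 1.2. De Giorgi's conjecture and its stable version

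De Giorgi's conjecture states that entire solutions that are monotone in one direction are one-dimensional, up to dimension eight. Its stable version makes the same claim for stable solutions, up to dimension seven.

For $\alpha=2$, the monotone conjecture was proved in dimensions two and three in [GG, AC], and up to dimension eight under a limit condition in [Sa]. Stable solutions in $\mathbb R^3$ were classified in [CFFFS] and, independently, in [LLW+]. The preprint [OAI] announces the classification up to dimension seven for the quartic potential.

For $\alpha=0$, stable solutions in $\mathbb R^3$ were classified by Chan, Fernández-Real, Figalli and Serra [CFFS]. Their strategy, which is also the basis of [CFFFS, LLW+], is to isolate a bounded cluster of non-flat points and then apply Pogorelov's argument [Po] on a level set.

To our knowledge, the stable conjecture in $\mathbb R^3$ has remained open for every $\alpha\in(0,2)$.

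### 1.3. The intermediate exponents

Each endpoint result rests on a regularity theory that is not available for $0<\alpha<2$.

For $\alpha=0$, distinct layers do not interact, and the main theorem of [CFFS] gives universal curvature bounds for the free boundary. For $\alpha>0$, two layers can overlap and attract each other without reaching the well. Moreover, for $\alpha\ge1$ the Alt–Phillips energy is convex, so all its critical points are stable. These include solutions whose zero set is a small ball or a point. Hence no local curvature estimate holds for the free boundary.

For $\alpha=2$, the proofs in $\mathbb R^3$ control the interaction through the theory of Wang and Wei [WW]. That theory needs nondegenerate wells, whereas for $\alpha<2$ the potential is not $C^2$ up to the wells.

### 1.4. Contributions of the paper

The notions of solution and of stability are given in Definition 3.1. For $\alpha\ge2/3$, stability is required only for variations compactly supported in $\Omega$. For $\alpha<2/3$ we include variations that move the free boundary and, as in [CFFS], we work with classical solutions.

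**Theorem 1.1.** *Let $\alpha\in(0,2)$, and let $u:\mathbb R^3\to[-1,1]$ be a stable solution of (1.1). Then $u$ is one-dimensional. More precisely, $\Omega$ is a possibly empty union of disjoint parallel slabs of width $2a$, and on each of them $u(x)=U(e\cdot x+c)$ for some $e\in\mathbb S^2$ and $c\in\mathbb R$.*

**Corollary 1.2.** *Let $\alpha\in[2/3,2)$, and let $u:\mathbb R^4\to[-1,1]$ be a nonconstant solution of (1.1) with $\partial_4u>0$ in $\Omega$. Then $u(x)=U(e\cdot x+c)$ for some $e\in\mathbb S^3$ and $c\in\mathbb R$.*

**Remark 1.3.** (i) The solutions listed in Theorem 1.1 satisfy the stability inequality, and they may have infinitely many layers. In particular, stable solutions need not have quadratic energy growth.

(ii) Corollary 1.2 makes no assumption on the limits as $x_4\to\pm\infty$. We do not prove it for $\alpha<2/3$, because those limits might not be classical solutions.

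(iii) We do not treat stable solutions in dimensions four to seven.

### 1.5. Structure of the paper

Section 2 outlines the argument. Sections 3 and 4 contain estimates valid in every dimension. Section 5 constructs the bounded cluster, and Section 6 derives a stability inequality on a level set. Theorem 1.1 and Corollary 1.2 are proved in Section 7.

## 2. Overview of the proof

### 2.1. The main steps

Write $u=U(\theta)$ and $\sigma=\nabla\theta$.

1. *The bad set.* Stability controls a measure $\mu$ that vanishes only for one-dimensional solutions. Where $\mu$ is small, $u$ is close to a family of parallel layers. As in [CFFS, Section 10], the remaining points form bounded clusters, separated by as large a distance as we wish. We fix a cluster made of $N$ balls, each of mass at least $\delta$.

2. *Separating the layers.* We need a test function that lives on one layer and vanishes on the next. A spatial cut-off is too expensive when the layers overlap. However, $\sigma$ reverses its direction between consecutive layers. We therefore cut off with a convex function of $\sigma$, which is a subsolution of the linearized equation. The cut then contributes a term of favorable sign, whatever the strength of the interaction.

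3. *The tails.* We also need $\sigma$ to point in the correct direction all the way to the free boundary, wherever that boundary is not close to another layer. This follows from a Hardy inequality and a De Giorgi iteration. The Hardy inequality also lets us join the separated layers to a single test function near the cluster.

4. *Gauss–Bonnet.* We obtain a stability inequality on a level set, with an additional gain of order $\delta N$. As in [CFFS], this gives quadratic intrinsic area growth, and a logarithmic cut-off yields a contradiction.

The use of $g(u)$ as a test function appears, for $\alpha=2$, in [LLW+]. Convex functions of the gradient generalize the test function $|\nabla u|$ of Sternberg and Zumbrun [SZ]. The use of De Giorgi's iteration on the tilt, driven by stability, is inspired by Bellettini [Be].

### 2.2. Notation

The constants $c,C>0$ depend only on $\alpha$ and on the dimension, unless stated otherwise. We write $A\approx B$ if $cA\le B\le CA$. Integrals involving $\sigma$ are taken over $\Omega$.

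## 3. Preliminaries

### 3.1. The notions of solution

Let $\theta:\mathbb R^n\to[-a,a]$ be defined by $u=U(\theta)$. Note that $a=\int_0^1dt/g>1$. In $\Omega$ we set
$$
\sigma:=\nabla\theta,\qquad G:=g(u)=U'(\theta),\qquad d:=a-|\theta|,\qquad q:=-p'(\theta)(1-|\sigma|^2),
$$
where $p:=U''/U'=g'(U)$. Equation (1.1) and its derivatives read
$$
\Delta\theta=p(\theta)(1-|\sigma|^2),\qquad \operatorname{div}(G^2\nabla\sigma)=-G^2q\,\sigma. \tag{3.1}
$$
We have $p'=(gg'')(U)$, and $g''(t)=\alpha(1-t^2)^{\alpha/2-2}\big((\alpha-1)t^2-1\big)<0$. With $\beta:=2/(2-\alpha)>1$ we have $1-|u|\approx d^\beta$, and so
$$
G\approx d^{\beta-1},\qquad |p(\theta)|\le C/d,\qquad 0<-p'(\theta)\le C/d^2,\qquad |p(\theta)|\ge c/d\ \text{ if }d\le a/2. \tag{3.2}
$$

A direct computation gives $\Delta G-(gg')'(u)G=qG$. Hence, for $\xi\in C^{0,1}_c(\Omega)$, the second variation in the direction $G\xi$ is twice
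$$
\int|\nabla(G\xi)|^2+(gg')'(u)(G\xi)^2=\int G^2\big(|\nabla\xi|^2-q\xi^2\big)=:\mathcal B(\xi).
$$

**Definition 3.1.** A *solution* of (1.1) is a function $u\in C^1(\mathbb R^n;[-1,1])$ that is smooth in $\Omega$ and solves the equation there. It is *classical* if $\Omega$ is locally a smooth domain, $\theta\in C^2(\overline\Omega)$, and $|\nabla\theta|=1$ on $\partial\Omega$. A solution is *stable* in the following cases:

- $\alpha\ge2/3$, and $\mathcal B(\xi)\ge0$ for all $\xi\in C_c^{0,1}(\Omega)$;
- $\alpha<2/3$, the solution is classical, and $\mathcal B(\xi)\ge0$ for all $\xi\in C_c^{0,1}(\overline\Omega)$.

In the second case, $\xi|_{\partial\Omega}$ is the normal velocity of the free boundary, up to sign. Near $\partial\Omega$, the substitution $\xi=|\sigma|\zeta$ turns $\mathcal B(\xi)\geq0$ into the Sternberg–Zumbrun inequality, the form of stability used in [CFFS].

### 3.2. Modica's inequality

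The potential is singular at the wells, so we include a proof of the gradient bound of [M1].

**Lemma 3.2.** *Every solution satisfies $|\sigma|\le1$ and $|\nabla\sigma|\le C/d$ in $\Omega$. In particular, $\theta$ is $1$-Lipschitz in $\mathbb R^n$ and $q\ge0$.*

*Proof.* Let $w=|\nabla u|$, $F=\Delta u$ and $P=w^2-G^2$. Then $P$ is continuous and vanishes outside $\Omega$. Also $uF\le0$. Where $P>0$,
$$
\Delta P=2|D^2u|^2-2F^2\ge 2F\,\nabla u\cdot\nabla P/w^2,
$$
because $D^2u\,\nabla u=\frac12\nabla P+F\nabla u$.

Suppose that $P(0)>0$. Let $m_R=1-|x|^2/R^2$, and consider a maximum point of $\log P+u^2/4+2\log m_R$ in $B_R\cap\{P>0\}$. There $w\,m_R\ge c$, where in this proof the constants also depend on $P(0)$. Hence
$$
\nabla P/P=-\tfrac u2\nabla u+Y,\qquad |Y|\le Cw/R,\qquad |\Delta\log m_R|\le Cw^2/R^2.
$$
The Laplacian is nonpositive at the maximum, which gives
$$
0\ge\Big(\frac{|u|}2-\frac CR\Big)|F|+\Big(\frac12-\frac{u^2}4-\frac CR\Big)w^2 .
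$$
Since $|F|\le C$ where $|u|\le1/2$, the first term is at least $-C/R$ for large $R$. As $w\ge c$, we reach a contradiction. Thus $|\sigma|\le1$.

The bound on $\nabla\sigma$ follows from (3.1), (3.2) and interior elliptic estimates in $B_{d(x)/2}(x)$. ∎

### 3.3. Stability up to the free boundary

Let $\mathcal T$ be the class of bounded, locally Lipschitz functions $\xi:\Omega\to\mathbb R$ with bounded support such that $|\nabla\xi|/(1+|\nabla\sigma|)$ is bounded. Define
$$
\mu:=G^2\big(|\nabla\sigma|^2+q\big)\mathbf 1_\Omega\,dx.
$$

**Lemma 3.3.** *Let $u$ be a stable solution. Then*
$$
\int\eta^2\,d\mu\le7\int G^2|\nabla\eta|^2\qquad\text{for all }\eta\in C_c^{0,1}(\mathbb R^n). \tag{3.3}
$$
*Moreover, for all $\xi\in\mathcal T$,*
$$
\mathcal B(\xi)\ge0\qquad\text{and}\qquad\int G^2\nabla\sigma_i\cdot\nabla\xi=\int G^2q\,\sigma_i\,\xi. \tag{3.4}
$$

*Proof.* Testing the equation for $\sigma$ with $\eta^2\sigma$ gives
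$$
\int G^2|\nabla\sigma|^2\eta^2\le2\int G^2q\eta^2+4\int G^2|\nabla\eta|^2 .
$$
So (3.3) follows from (3.4). For the same reason, it holds for $\eta\in C_c^{0,1}(\Omega)$.

If $\alpha<2/3$, functions in $\mathcal T$ are Lipschitz up to $\partial\Omega$. Also, $G=0$ on $\partial\Omega$, so integrating by parts produces no boundary term. This gives (3.4).

Now let $\alpha\ge2/3$, that is, $\beta\ge3/2$. In $\{0<d<a\}$ we have $\Delta d=|p|(1-|\sigma|^2)\ge0$. For $0<\tau<s\le a/4$, test this inequality with
$$
\eta^2\min\big\{(d-\tau)_+,\ s,\ \tfrac{4s}a(\tfrac{3a}4-d)_+\big\}
$$
and let $\tau\to0$. We obtain $\int_{B_R\cap\{d<s\}}|\nabla d|^2\le C_Rs$.

Let $\chi_j$ vanish for $d\le j^{-2}$, equal one for $d\ge j^{-1}$, and be affine in $\log d$ in between. Summing over dyadic values $s\in[j^{-2},j^{-1}]$,
$$
\int_{B_R}G^2|\nabla\chi_j|^2\le\frac{C_R}{(\log j)^2}\sum_s s^{2\beta-3}\le\frac{C_R}{\log j}.
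$$
Applying (3.3) to $\eta\chi_j$ and using Fatou's lemma, we get (3.3) in general. Hence $\mu$ is locally finite. For $\xi\in\mathcal T$, it follows that $\xi\chi_j\to\xi$ in the norm $\big(\int G^2(|\nabla\xi|^2+q\xi^2)\big)^{1/2}$, and (3.4) follows. ∎

## 4. The tails of a layer

We start with a Hardy inequality, which holds because the layers have finite width.

**Lemma 4.1.** *Let $u$ be a stable solution, and let $\xi\in\mathcal T$ vanish in $\{d>s\}$, where $s\le a/2$. Then*
$$
\int G^2\xi^2\le Cs^2\int G^2|\nabla\xi|^2.
$$

*Proof.* In $\{\tau<d<a\}$ we have $\nabla G\cdot\nabla d\ge0$, and so
$$
\operatorname{div}\big(G^2(d-\tau)\nabla d\big)\ge G^2\big(|\sigma|^2+(d-\tau)|p|(1-|\sigma|^2)\big).
$$
Multiply by $\xi^2$, integrate over $\{d>\tau\}$, and let $\tau\to0$. Since $d|p|\ge c$ on the support of $\xi$, we get $c\int G^2\xi^2\le2s\int G^2|\xi||\nabla\xi|$. We conclude by the Cauchy–Schwarz inequality. ∎

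Next we show that a small average tilt gives a pointwise bound, however close we are to the free boundary.

**Lemma 4.2.** *Let $u$ be a stable solution, $e\in\mathbb S^{n-1}$, and $\frac12\le\lambda\le1$. Set $\xi=(\lambda-\sigma\cdot e)_+$. Then*
$$
\int G^2|\nabla(\chi\xi)|^2\le5\int G^2\xi^2|\nabla\chi|^2\qquad\text{for all }\chi\in C_c^{0,1}(\mathbb R^n). \tag{4.1}
$$
*Moreover, there is $C_1=C_1(n,\alpha)$ such that the following holds. If $0<\kappa\le1/8$, $\lambda+\kappa\le1$, $x_0\in\Omega$, and*
$$
\int_{B_\kappa(x_0)}G^2(\lambda+\kappa-\sigma\cdot e)_+^2\le\kappa^{C_1},
$$
*then $\sigma(x_0)\cdot e\ge\lambda$.*

*Proof.* Testing the equation for $\sigma\cdot e$ with $\chi^2\xi$ gives
$$
0\le\mathcal B(\chi\xi)=\int G^2\xi^2|\nabla\chi|^2-\lambda\int G^2q\chi^2\xi .
$$
Since $\xi\le2$, we deduce $\int G^2q\chi^2\xi^2\le4\int G^2\xi^2|\nabla\chi|^2$. This proves (4.1).

For the second part, let $B^k$ be the ball centered at $x_0$ of radius $\kappa(1+2^{-k})/2$. Set
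$$
\xi_k=(\lambda+2^{-k}\kappa-\sigma\cdot e)_+,\qquad Y_k=\int_{B^k}G^2\xi_k^2,\qquad d_k=\sup\{d(x):x\in B^k\cap\Omega,\ \xi_k(x)>0\},
$$
with $\sup\varnothing=0$.

Suppose that $x\in B^{k+1}$ and $\xi_{k+1}(x)>0$. By Lemma 3.2, $\xi_k\ge2^{-k-2}\kappa$ in a ball of radius $c2^{-k}\kappa\,d(x)$ around $x$, and this ball is contained in $B^k$. By (3.2),
$$
d_{k+1}^{\,\ell}\le C(2^k/\kappa)^{n+2}Y_k,\qquad \ell:=n+2\beta-2.
$$
On the other hand, (4.1) and Lemma 4.1, applied to a cut-off of $\xi_{k+1}$, give
$$
Y_{k+2}\le C(2^k/\kappa)^2d_{k+1}^2Y_{k+1}.
$$
(This is trivial if $d_{k+1}>a/2$, because $Y_k$ is nonincreasing.)

Therefore $Y_{k+2}\le(2^k/\kappa)^CY_k^{1+2/\ell}$. If $Y_0\le\kappa^{C_1}$ with $C_1$ large, then $Y_k\to0$. Thus $\sigma\cdot e\ge\lambda$ in $B_{\kappa/2}(x_0)\cap\Omega$. ∎

## 5. The bad set

From here until Section 7.2, $u$ is a stable solution in $\mathbb R^3$.

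We call a continuous function $\theta_*:\mathbb R^3\to[-a,a]$ a *stack* if $\{|\theta_*|<a\}$ is a union of disjoint parallel slabs of width $2a$, on each of which $\theta_*$ is affine with unit gradient. By continuity, consecutive slabs have opposite gradients. Theorem 1.1 says that $\theta$ is a stack.

**Lemma 5.1.** *If $\mu=0$, then $\theta$ is a stack. Moreover, given $\varepsilon>0$, the following holds for all $\delta>0$ small enough, depending only on $\varepsilon$ and $\alpha$. If $\mu(B_{1/\delta}(x_0))\le\delta$, then there is a stack $\theta_*$ such that*
$$
|\theta-\theta_*|\le\varepsilon\ \text{ in }B_{10a}(x_0),\qquad|\sigma-\nabla\theta_*|+|\nabla\sigma|\le\varepsilon\ \text{ in }B_{10a}(x_0)\cap\{d\ge2\varepsilon\}.
$$

*Proof.* If $\mu=0$, then $\sigma$ is a constant unit vector on each component of $\Omega$. Each component is then open and relatively closed in a slab of width $2a$, so it equals that slab. Disjoint slabs are parallel, so $\theta$ is a stack.

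For the second part, take solutions $\theta_j$ with $\mu_j(B_j)\le1/j$. By Lemma 3.2, a subsequence converges locally uniformly to some $\theta_*$. The convergence is smooth in $\{|\theta_*|<a\}$, and there $D^2\theta_*=0$ and $|\nabla\theta_*|=1$. As before, $\theta_*$ is a stack. ∎

Define the *bad set*
$$
X:=\{x:\mu(B_{1/\delta}(x))>\delta\}.
$$
Let $Z\subset X$ be a maximal set of points at mutual distance at least $2/\delta$. The next lemma is a version of the clean annulus lemma of [CFFS].

**Lemma 5.2.** *If $X\ne\varnothing$, then for every $\Lambda>0$ there is a finite nonempty set $Z_0\subset Z$ whose points are at distance greater than $\Lambda$ from $Z\setminus Z_0$.*

*Proof.* Join two points of $Z$ when their distance is at most $\Lambda$. We show that every component of this locally finite graph is finite.

Otherwise, for every $k$ there is a path of distinct points $z_1,\dots,z_k$. Let $\varrho$ be the distance to $\bigcup_iB_{1/\delta}(z_i)$. In this proof, constants may depend on $\delta$ and $\Lambda$. For $0\le t\le k$, the set $\{\varrho\le t\}$ is covered by $Ck/(1+t)$ balls of radius $C(1+t)$. So its volume is at most $Ck(1+t)^2$.

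Apply (3.3) with $\eta=\big(1-\log(1+\varrho)/\log(1+k)\big)_+$. Since $G\le1$, we obtain $\delta k\le Ck/\log k$, which is false for large $k$. ∎

## 6. Separating the layers

### 6.1. A convex cut-off in the gradient

Let
$$
\Phi_0(\sigma):=\tfrac1{10}+\tfrac9{20}(1+|\sigma|^2).
$$
For $|\sigma|\le1$ we have $\frac12<\Phi_0\le1$ and $\Phi_0-\sigma\cdot\nabla\Phi_0\ge\frac1{10}$.

**Lemma 6.1.** *There are $c_0\in(0,\frac1{10})$ and a smooth function $\Phi(\sigma,\mathbf n)\le1$ on $\overline{B_1}\times\mathbb S^2$ such that*
$$
D^2_\sigma\Phi\ge c_0I,\qquad\Phi-\sigma\cdot\nabla_\sigma\Phi\ge\tfrac1{10},
$$
*and*
$$
\Phi=\Phi_0\ \text{ if }\sigma\cdot\mathbf n\ge1-c_0,\qquad \Phi\ge c_0\ \text{ if }\sigma\cdot\mathbf n\ge-c_0,\qquad\Phi<0\ \text{ if }\sigma\cdot\mathbf n\le-1+c_0.
$$

*Proof.* Choose a smooth function $h$ on $[-1,1]$ such that
$$
h=1\text{ near }1,\qquad 0\le h'\le\tfrac23,\qquad h'=\tfrac23\text{ on }[-1,\tfrac9{10}],\qquad(1-z)|h''(z)|\le\tfrac1{40}.
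$$
This is possible by taking $h'$ to be a slowly varying function of $\log(1-z)$. Then $h-zh'\ge\frac13$, $h\ge\frac13$ on $[0,1]$, and $h(-1)<-\frac14$.

Set $A=(1+|\sigma|^2)/2$, $z=\sigma\cdot\mathbf n/A\in[-1,1]$, and $H=Ah(z)$. Differentiating in $\sigma$,
$$
D^2H=(h-zh')I+\frac{h''}A(\mathbf n-z\sigma)\otimes(\mathbf n-z\sigma),\qquad H-\sigma\cdot\nabla H=(h-zh')\frac{1-|\sigma|^2}2.
$$
Since $|\mathbf n-z\sigma|^2=1-z^2$ and $A\ge\frac12$, we get $D^2H\ge(\frac13-\frac1{10})I$.

Let $\Phi=\frac1{10}+\frac9{10}H$. It equals $\Phi_0$ near $\sigma=\mathbf n$, it is negative at $\sigma=-\mathbf n$, and it is at least $\frac14$ where $\sigma\cdot\mathbf n\ge0$. The lemma follows by choosing $c_0$ small. ∎

### 6.2. The geometry around a cluster

We choose the parameters in the order $\varepsilon,\delta,L,\Lambda$. The number $\varepsilon$ is small depending on $\alpha$, and $\delta$ is as in Lemma 5.1. The integer $L\ge10/\delta+10a$ is large depending on $\varepsilon$ and $\delta$, and $\Lambda\ge100L^2$. We write $o(1)$ for quantities that tend to zero with $\varepsilon$, uniformly in the other parameters.

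Assume that $X\ne\varnothing$, take $Z_0$ from Lemma 5.2, and set
$$
N:=\#Z_0,\qquad D(x):=\operatorname{dist}(x,Z_0).
$$
Then
$$
\mu(\{D\le L\})\ge\delta N,\qquad X\cap\{L\le D\le\Lambda/2\}=\varnothing. \tag{6.1}
$$

By Sard's theorem, $\theta$ has a regular value $t_0\in(-\varepsilon,\varepsilon)$. Thus $\Sigma:=\{\theta=t_0\}$ is a smooth, properly embedded surface, possibly empty, with unit normal $\nu=\sigma/|\sigma|$. Define
$$
S:=\Sigma\cap\{L<D<\Lambda/2\},\qquad M:=S\times(-a-\tfrac12,a+\tfrac12),\qquad F(y,s):=y+s\nu(y).
$$

By Lemma 5.1, near a point outside $X$ the surface $\Sigma$ consists of one graph over the mid-plane of each slab, with $C^2$ norm at most $C\varepsilon$. Hence $F$ is a local diffeomorphism, and the pulled-back Euclidean metric is within a factor $1+C\varepsilon$ of the product metric.

Mid-planes are at least $2a>2$ apart. So each point has at most two preimages under $F$. If it has two, they belong to consecutive layers, whose normals are almost opposite.

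We give $M$ the pulled-back metric, and we identify functions on $\mathbb R^3$ with their compositions with $F$. The identity in (3.4) then holds on $M$, by a partition of unity. Lemma 4.1 holds on $M$ with the same proof.

For $y\in S$, let $\mathbf n(y)$ be the unit vector in the direction of $\int_{-a/2}^{a/2}\sigma(y,s)\,ds$. Then $|\mathbf n-\nu|\le C\varepsilon$ and
$$
|\nabla\mathbf n(y)|^2\le C\int_{-a/2}^{a/2}|\nabla\sigma(y,s)|^2\,ds. \tag{6.2}
$$

**Lemma 6.2.** *For $\varepsilon$ small, the following hold.*

1. *If $|s|\le a$, then $|\theta(y,s)-s|\le C\varepsilon$. At a point of $M$ where $d\ge2\varepsilon$, either $|s|\le a$ and $|\sigma-\mathbf n|\le C\varepsilon$, or $|s|>a$ and $|\sigma+\mathbf n|\le C\varepsilon$, or $d\le C\varepsilon$ and $|\sigma\cdot\mathbf n|\ge1-C\varepsilon$.*
2. *At every point of $M\cap F^{-1}(\Omega)$ with $|s|\ge a+\frac14$, we have $\sigma\cdot\mathbf n\le-1+c_0/2$.*
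3. *Every $x\in\Omega$ with $2L\le D(x)\le5L$ has a preimage in $M$ at which $\sigma\cdot\mathbf n\ge-c_0$.*

*Proof.* Part (1) follows from Lemma 5.1 applied at $y$. Indeed, the normal segment can only meet the slab of $y$ and the two adjacent slabs, because the next ones are at distance at least $3a-C\varepsilon$.

For the other parts, let $\kappa=c_0/8$, and let $\theta_*$ be a stack approximating $\theta$ near a point $x\in\Omega$. We claim that
$$
\text{if all slabs of }\theta_*\text{ meeting }B_\kappa(x)\text{ have gradient }e,\text{ then }\sigma(x)\cdot e\ge1-c_0/4. \tag{6.3}
$$
Indeed, in $B_\kappa(x)$ the function $(1-\kappa-\sigma\cdot e)_+$ vanishes outside $\{d<2\varepsilon\}$. On that set, $G^2\le C\varepsilon^{2\beta-2}$. So Lemma 4.2 applies with $\lambda=1-2\kappa$.

In (2), the ball $B_\kappa(F(y,s))$ can only meet a slab adjacent to that of $y$. So (6.3) gives the result.

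In (3), consider the mid-planes within distance $a+\frac14$ of $x$. Each of them provides a preimage of $x$.

- If there are two, their gradients are opposite, and one of the preimages has $\sigma\cdot\mathbf n\ge-C\varepsilon$.
- If there is one, no other slab meets $B_\kappa(x)$, and we use (6.3).
- If there is none, then (6.3) applies to both $e$ and $-e$, which is impossible. ∎

### 6.3. The inequality on a single layer

On $M\cap F^{-1}(\Omega)$, define
$$
f:=\Phi(\sigma,\mathbf n),\qquad E:=\{|\sigma\cdot\mathbf n|\le1-c_0\},\qquad\Gamma:=\sum_iD^2_\sigma\Phi(\partial_i\sigma,\partial_i\sigma)+\frac q{10}.
$$
Then $\Gamma\ge c_0(|\nabla\sigma|^2+q)$. By Lemma 6.2, $f_+$ vanishes for $|s|\ge a+\frac14$, and $E\subset\{d<2\varepsilon\}$. In particular,
$$
G^2=o(1)\quad\text{on }E. \tag{6.4}
$$
Outside $E$, either $f<0$ or $f=\Phi_0(\sigma)$. We write $\mathcal B_M$ for the form $\mathcal B$ computed on $M$.

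**Lemma 6.3.** *Let $\omega\ge0$ be Lipschitz on $M$ and vanish for $y$ outside a compact subset of $S$. Then*
$$
\mathcal B_M(\omega f_+)\le\int_MG^2f_+^2|\nabla\omega|^2-\int_MG^2\omega^2f_+\Gamma\,\big(1-\tfrac12\mathbf 1_E\big)+C\int_EG^2\big(\omega^2|\nabla\mathbf n|^2+|\nabla\omega|^2\big).
$$

*Proof.* Let $\varphi(t)=\min\{t,\frac12-t\}_+$, and set $\zeta=\omega^2(f_++\tau\varphi(f))$ for a small $\tau\in(0,1)$.

Test the equation for $\sigma$ with $\zeta\nabla_\sigma\Phi$, and use Lemma 6.1. Within $\{f>0\}$, the function $\Phi$ depends on $\mathbf n$ only on $E_+:=E\cap\{f>0\}$. So we obtain
$$
\int_MG^2(\nabla f\cdot\nabla\zeta-qf\zeta)\le-\int_MG^2\zeta\Gamma+C\int_{E_+}G^2|\nabla\mathbf n|\big(|\nabla\zeta|+\zeta|\nabla\sigma|\big). \tag{6.5}
$$

The term $\omega^2f_+$ of $\zeta$ contributes exactly $\mathcal B_M(\omega f_+)-\int_MG^2f_+^2|\nabla\omega|^2$ to the left-hand side.

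The function $\varphi(f)$ vanishes outside $E_+$, since $\Phi_0>\frac12$. Moreover, $\varphi'(f)=1$ where $0<f<\frac14$. Where $f\ge\frac14$, we have $|\nabla f|^2\le Cf\Gamma+C|\nabla\mathbf n|^2$. Hence the term $\tau\omega^2\varphi(f)$ contributes at least
$$
\tau\int_{E_+}G^2\Big(\tfrac12\omega^2|\nabla f|^2-C\omega^2f\Gamma-C\omega^2|\nabla\mathbf n|^2-C|\nabla\omega|^2\Big).
$$

Finally, $|\nabla\zeta|\le C\omega^2|\nabla f|+C\omega|\nabla\omega|$ and $\omega^2f_+\le\zeta\le2\omega^2f_+$. By Young's inequality, the last term in (6.5) is at most
$$
\int_{E_+}G^2\Big(\tfrac\tau2\omega^2|\nabla f|^2+\tau\omega^2f\Gamma+\tfrac C\tau\big(\omega^2|\nabla\mathbf n|^2+|\nabla\omega|^2\big)\Big).
$$
The terms in $|\nabla f|^2$ cancel. We conclude by fixing $\tau$ small. ∎

### 6.4. The stability inequality on a level set

Let $m:=\int_{-a}^a(U')^2$, and fix $b\in(a/2,a)$ such that $\int_{-b}^b(U')^2\ge\frac9{10}m$.

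For $|t|\le b$ and $y\in S$, let $F_t(y)$ be the unique point $F(y,s)$ with $|s|<a$ at which $\theta=t$. The differential of $F_t$ is within $C\varepsilon$ of an isometry. We denote by $A_t(y)$ the second fundamental form of $\{\theta=t\}$ at $F_t(y)$.

**Proposition 6.4.** *Let $\varepsilon$ be small and $L$ large. Let $\psi:\Sigma\to[0,1]$ be Lipschitz, equal to one on $\{D\le6L\}$, and supported in $\{D\le\Lambda/3\}$. Then*
$$
\delta N\le C\int_\Sigma|\nabla\psi|^2, \tag{6.6}
$$
*and there is $t\in(-b,b)$ such that*
$$
\int_{S\cap\{D\ge4L\}}|A_t|^2\psi^2\le2\int_\Sigma|\nabla\psi|^2. \tag{6.7}
$$

*Proof.* We divide the proof into three steps.

**Step 1: the test function.** Let $\eta$ and $\tilde\eta$ be the cosine and the sine of $\frac\pi2\min\{(D-3L)_+,1\}$. They are locally constant outside the joining region $\mathcal J:=\{3L\le D\le3L+1\}$. On $M$ set $\omega:=\tilde\eta\,\psi(y)$, and on $\Omega$ define
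$$
\xi(x)^2:=\eta^2\Phi_0(\sigma)^2+\sum_{F^{-1}(x)}\omega^2f_+^2.
$$
Since $f_+$ vanishes for $|s|\ge a+\frac14$, we have $\xi\in\mathcal T$. As $\xi$ is the Euclidean norm of a vector,
$$
|\nabla\xi|^2\le|\nabla(\eta\Phi_0)|^2+\sum_{F^{-1}(x)}|\nabla(\omega f_+)|^2. \tag{6.8}
$$

This can be improved at points $x\in\mathcal J\cap\Omega$ with no preimage in $E$. By Lemma 6.2(3), such a point has a preimage with $\sigma\cdot\mathbf n>1-c_0$. Any other preimage has almost opposite normal, so $f<0$ there. Thus $\xi=\Phi_0(\sigma)$ near $x$, and the right-hand side of (6.8) exceeds the left-hand side by $\Phi_0^2(|\nabla\eta|^2+|\nabla\tilde\eta|^2)$.

Testing the equation for $\sigma$ with $\eta^2\Phi_0\nabla_\sigma\Phi_0$ gives
$$
\mathcal B(\eta\Phi_0)\le\int G^2\Phi_0^2|\nabla\eta|^2-c\int\eta^2\,d\mu.
$$
We add this to Lemma 6.3. By the improvement of (6.8), the terms in $|\nabla\eta|^2$ and $|\nabla\tilde\eta|^2$ cancel except over $E$. Since $\mathcal B(\xi)\ge0$, and $\psi=1$ wherever $\nabla\tilde\eta\neq0$, we arrive at
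$$
\mathcal G\le\int_MG^2f_+^2|\nabla\psi|^2+C\int_EG^2\big(\omega^2|\nabla\mathbf n|^2+|\nabla\psi|^2\big)+C\int_{E\cap F^{-1}(\mathcal J)}G^2, \tag{6.9}
$$
where
$$
\mathcal G:=c\int\eta^2\,d\mu+\int_MG^2\omega^2f_+\Gamma\,\big(1-\tfrac12\mathbf 1_E\big).
$$

We record two lower bounds for $\mathcal G$. Set
$$
\mu_0:=\mu(\{D\le5L\}),\qquad I:=\int_{\{(y,s)\in M:\ D(y)\ge4L,\ |s|<a,\ |\theta|\le b\}}G^2\psi^2|\nabla\sigma|^2.
$$
Lemma 6.2(3) gives $f\ge c_0$ at some preimage of each point of $\Omega\cap\{2L\le D\le5L\}$. On the domain of $I$, we have $f=\Phi_0(\sigma)=1-o(1)$ and $\Gamma\ge\frac9{10}|\nabla\sigma|^2$. Therefore
$$
\mathcal G\ge c\mu_0\ge c\delta N,\qquad\mathcal G\ge\big(\tfrac9{10}-o(1)\big)I. \tag{6.10}
$$

**Step 2: the joining region.** We show that the last term in (6.9) is $o(1)\mu_0$.

Let $\chi_0$ be a Lipschitz function with $\chi_0(t)=1$ for $|t|\le1-c_0$ and $\chi_0(t)=0$ for $|t|\ge1-c_0/2$. Set $k:=\chi_0(\sigma\cdot\mathbf n)$. By Lemma 6.2, $k$ vanishes for $d\ge2\varepsilon$ and for $|s|\ge a+\frac14$. For $0\le j\le L$, let
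$$
K_j:=\int_{F^{-1}(\{3L-j\le D\le3L+1+j\})}G^2k^2.
$$
Apply Lemma 4.1 on $M$ to the product of $k$ with a cut-off in $D$ that has a transition of unit width. Using (6.2), we get
$$
K_j\le C\varepsilon^2(\mu_0+K_{j+1})\qquad\text{for }0\le j<L.
$$
Also $K_L\le CNL^3$. Iterating, for $\varepsilon$ small,
$$
K_0\le C\varepsilon^2\mu_0+C2^{-L}L^3N.
$$
We take $L$ so large that $2^{-L}L^3\le\varepsilon\delta$. Then $K_0\le C\varepsilon\mu_0$ by (6.1). Since $k=1$ on $E$, the claim follows.

**Step 3: conclusion.** By (6.2) and (6.4), the second term in (6.9) is at most
$$
o(1)\Big(\mu_0+I+\int_\Sigma|\nabla\psi|^2\Big).
$$
For the first term, we use $f_+\le1$ and Lemma 6.2(1). Where $f>0$, either $G=o(1)$, or $|s|\le a$ and $G=U'(s)+o(1)$. So this term is at most $(m+o(1))\int_\Sigma|\nabla\psi|^2$.

Absorbing the errors by means of (6.10), we conclude that
$$
\mathcal G\le(m+o(1))\int_\Sigma|\nabla\psi|^2.
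$$
This gives (6.6), and also $I\le\frac32m\int_\Sigma|\nabla\psi|^2$.

Finally, $|A_t|\le|\nabla\sigma|/|\sigma|$. By the coarea formula,
$$
\int_{-b}^bU'(t)^2\int_{S\cap\{D\ge4L\}}|A_t|^2\psi^2\,d\mathcal H^2\,dt\le(1+o(1))I.
$$
Since $\frac32\cdot\frac{10}9<2$, some $t$ satisfies (6.7). ∎

## 7. Proofs of Theorem 1.1 and its corollary

### 7.1. Proof of Theorem 1.1

We use the integrated Gauss–Bonnet inequality of [CFFS, Lemma 10.16]. It is stated there for surfaces in $\mathbb R^3$, but both the statement and its proof are intrinsic. After an application of Fubini's theorem, it reads as follows.

**Lemma 7.1** ([CFFS]). *Let $\rho$ be the distance to a compact subset of a smooth oriented Riemannian surface with Gauss curvature $K$. For a.e. $0<r_1<r_2$ such that $\{r_1<\rho<r_2\}$ is relatively compact,*
$$
\mathcal H^2(\{r_1<\rho<r_2\})\le\frac12\int_{\{r_1<\rho<r_2\}}K_-(r_2-\rho)^2+(r_2-r_1)\mathcal H^1(\{\rho=r_1\})+\frac{(r_2-r_1)^2}2\int_{\{\rho=r_1\}}(\Delta\rho)_+.
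$$

If $K\ge-1$ on $\{0<\rho<2\}$, then $\Delta\rho\le C$ on $\{1<\rho<2\}$ by Laplacian comparison. Averaging over $r_1\in(1,2)$ then gives, for $R\ge2$,
$$
\mathcal H^2(\{0<\rho<R\})\le\frac12\int_{\{\rho>0\}}K_-(R-\rho)_+^2+CR^2\,\mathcal H^2(\{0<\rho<2\}). \tag{7.1}
$$

*Proof of Theorem 1.1.* By Lemma 5.1, it suffices to show that $\mu=0$. Suppose not. Fix $\varepsilon$ small, and then $\delta$ so small that $X\ne\varnothing$. Fix $L$ as in Proposition 6.4, and let $\Lambda$ be large.

Let $\rho$ be the intrinsic distance in $\Sigma$ to $\mathcal K:=\Sigma\cap\{D\le6L\}$. We set $\rho=\infty$ on the components that do not meet $\mathcal K$. Define
$$
V(R):=\mathcal H^2(\{0<\rho<R\}).
$$
The surface $S$ has bounded area in each unit ball. Hence
$$
V(R)\le CN(L+R)^3\qquad\text{for }R\le\Lambda/4. \tag{7.2}
$$

Let $\lambda=1+C\varepsilon$ with $C$ sufficiently large, and let $3\le R\le\Lambda/8$. Apply Proposition 6.4 to $\psi=(1-\rho/(\lambda R))_+$. We find $t$ such that
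$$
\int_{\{\rho>0\}}|A_t|^2(\lambda R-\rho)_+^2\le2V(\lambda R). \tag{7.3}
$$

Using a partition of unity, give $\Sigma$ a metric that equals the pull-back under $F_t$ on $\{5L\le D\le\Lambda/3\}$. We can arrange that its lengths are everywhere within a factor $\lambda^{1/2}$ of the original ones. On that region, its curvature satisfies $|K|\le\frac12|A_t|^2\le1$.

Apply (7.1) in this metric, with radius $\lambda^{1/2}R$, and return to the original metric. By (7.2) and (7.3),
$$
V(R)\le\big(\tfrac12+o(1)\big)V(\lambda R)+CR^2V(3)\le\tfrac23V(\lambda R)+CNL^3R^2.
$$
We may assume that $\lambda^6\le\frac32$. Iterate this inequality until the radius exceeds $\Lambda/8$, and then use (7.2). For $3\le R\le\sqrt\Lambda$ we obtain
$$
V(R)\le CNL^3R^2+C(R/\Lambda)^6N\Lambda^3\le CNL^3R^2.
$$

Now apply (6.6) with $\psi=\big(1-\log(1+\rho)/\log(1+\sqrt\Lambda)\big)_+$. The quadratic area bound gives
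$$
\delta N\le C\int_\Sigma|\nabla\psi|^2\le\frac{CNL^3}{\log\Lambda}.
$$
The number $N\ge1$ cancels, and neither $\delta$ nor $L$ depends on $\Lambda$. This is a contradiction for large $\Lambda$. ∎

### 7.2. Proof of Corollary 1.2

The scheme is classical [AAC, JM, Sa]. We give the details because the usual comparison and flatness arguments are written for smooth potentials. We divide the proof into four steps.

**Step 1: the limits.** The function $\sigma_4>0$ solves $\operatorname{div}(G^2\nabla\sigma_4)+G^2q\sigma_4=0$ in $\Omega$, so $u$ is stable. Write $x=(x',x_4)$, and let $u^\pm(x')=\lim_{x_4\to\pm\infty}u$.

By Lemma 3.2 and interior estimates, the translates of $u$ converge to $u^\pm$ in $C^1_{\rm loc}$, and smoothly where $|u^\pm|<1$. Stability passes to the limit, and a long cut-off in $x_4$ shows that $u^\pm$ are stable in $\mathbb R^3$. By Theorem 1.1, they are one-dimensional.

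Fix $x_0\in\Omega$. It suffices to prove that $\sigma$ is a constant unit vector near $x_0$. Indeed, $\theta$ is then a stack, and $\partial_4u>0$ allows only one slab.

If $u^-=1$ on a plane $P$, then $u=1$ and $\nabla u=0$ on $P\times\mathbb R$. We may then replace $u$ by $1$ on the side of $P\times\mathbb R$ that does not contain $x_0$. The result is again a monotone solution. We do this for the nearest such planes on both sides of $x_0'$. We then do the same, with the value $-1$, for the planes on which $u^+=-1$.

After these replacements, $u^-$ is either $-1$ or the maximum of at most two functions of the form $U(e\cdot x'+c)$. Similarly, $u^+$ is either $1$ or the minimum of at most two such functions.

**Step 2: $u$ is a minimizer.** Let $v$ be Lipschitz, with $|v|\le1$ and $v=u$ outside a ball $B$.

Each function $\phi=U(e\cdot x+c)$ minimizes $J$. Indeed, $|\nabla v|^2+g(v)^2\ge2g(v)\partial_ev$, the right-hand side is a divergence, and equality holds for $\phi$. We also have
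$$
J(\max\{v,\phi\})+J(\min\{v,\phi\})=J(v)+J(\phi).
$$
So truncating $v$ by the layers of $u^\pm$ does not increase its energy, and we may assume that $u^-\le v\le u^+$.

Truncating further between $u(\cdot-Te_4)$ and $u(\cdot+Te_4)$ changes the energy by an amount that tends to zero as $T\to\infty$. So we may assume that $v$ lies between these two translates.

For $u^-(x')<t<u^+(x')$, let $\mathbf p(x',t)$ be the value of $\nabla u$ at the point above $x'$ where $u=t$. The translates of $u$ form a field of solutions. Hence
$$
\mathbf X(x,t):=\big(2\mathbf p,\ |\mathbf p|^2-g(t)^2\big)
$$
is divergence free in this region; this is the calibration of [AAC]. It is bounded by $Cg(t)$, so a cut-off in $t$ shows that it has no flux through $t=\pm1$.

Therefore $\int_B\big(2\mathbf p\cdot\nabla v-|\mathbf p|^2+g(v)^2\big)$, with $\mathbf p$ evaluated on the graph of $v$, has the same value for $v$ and for $u$. This quantity is at most $J(v;B)$, and it equals $J(u;B)$ when $v=u$. Thus $u$ is a minimizer.

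**Step 3: small tilt at large scales.** Let $\mathcal E:=(|\nabla u|^2+G^2)\,dx$, and note that $G^2dx\le\mathcal E\le2G^2dx$. Comparison with a constant gives $\mathcal E(B_r(x))\le Cr^3$ for all $x$ and $r>0$.

We use the Modica–Mortola theorem [M2] (see also [CC]). Along a sequence $R\to\infty$, the functions $u(R\,\cdot)$ converge in $L^1_{\rm loc}$ to $\pm1$ on a perimeter-minimizing set and its complement. The rescaled energies converge to $2\int_{-1}^1g$ times its perimeter measure.

In $\mathbb R^4$, such a set is a half-space, or is empty, or is the whole space. Let $e$ be its inner normal in the first case, and any unit vector otherwise. Since
$$
G^2|\sigma-e|^2=|\nabla u|^2+G^2-2\,\partial_e\Big(\int_{-1}^ug\Big),
$$
we obtain, along the sequence,
$$
R^{-3}\int_{B_{2R}}G^2|\sigma-e|^2\to0. \tag{7.4}
$$

**Step 4: pointwise flatness.** The tensor $(|\nabla u|^2+G^2)I-2\nabla u\otimes\nabla u$ is divergence free in $\Omega$. Test it with $\phi$ times a radial field, where $0\le\phi\in\mathcal T$, using the cut-offs $\chi_j$ of Lemma 3.3. Since $|\nabla u|\le G$, this gives the weighted monotonicity formula
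$$
\frac d{dr}\Big(r^{-3}\int_{B_r(x)}\phi\,d\mathcal E\Big)\ge-r^{-3}\int_{B_r(x)}|\nabla\phi|\,d\mathcal E. \tag{7.5}
$$

Fix $\lambda\in[\frac12,1)$; from now on, constants may depend on $\lambda$. Set
$$
\kappa_k=(1-\lambda)2^{-k-3},\quad\xi_k=(\lambda+2\kappa_k-\sigma\cdot e)_+,\quad R_k=(1+2^{-k})R,\quad Y_k=\int_{B_{R_k}}\xi_k^2\,d\mathcal E.
$$
Let $\phi=\chi^2\xi_k^2$, where $\chi$ equals one in $B_{(R_k+R_{k+1})/2}$, is supported in $B_{R_k}$, and satisfies $|\nabla\chi|\le C2^k/R$. By (4.1),
$$
\int|\nabla\phi|\,d\mathcal E\le C2^kY_k/R.
$$

Suppose that $x\in B_{R_{k+1}}\cap\Omega$ and $\xi_{k+1}(x)>0$. By Lemma 4.2, $\int_{B_1(x)}\phi\,d\mathcal E\ge c_k:=\kappa_k^{C_1}$. Integrate (7.5) from $1$ to $r_k:=(2Y_k/c_k)^{1/3}>1$. We find $r\in[1,r_k]$ such that
$$
\mathcal E(B_{5r}(x))\le Cr^3\le\frac{Cr_k}{c_k}\int_{B_r(x)}|\nabla\phi|\,d\mathcal E.
$$
By Vitali's covering lemma,
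$$
Y_{k+1}\le4\,\mathcal E\big(B_{R_{k+1}}\cap\{\xi_{k+1}>0\}\big)\le C^{k+1}Y_k^{4/3}/R.
$$
Thus $y_k:=Y_k/R^3$ satisfies $y_{k+1}\le C^{k+1}y_k^{4/3}$. By (7.4), $y_0$ is as small as we wish. Hence $y_k\to0$, and $\sigma\cdot e\ge\lambda$ in $B_R\cap\Omega$.

Letting $R\to\infty$ and then $\lambda\to1$, we conclude that $\sigma=e$ in $\Omega$. ∎
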